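\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{The Sharp Uniqueness Threshold for the Transport Equation with Fractional Sobolev Velocity and Density}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u\in L^1_tW^{s,p}_x(\T^d)$ be divergence-free, with $0<s\le1$. We prove that the transport equation has at most one solution in $L^\infty_tW^{\sigma,r}_x$, $0\le\sigma<1$, if
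\[
s+q\sigma-1>d\Big(\frac1p+\frac qr-1\Big)_+\qquad\text{for some } q\in\Big[1-\frac1d,\,2\Big].
\]
If the opposite strict inequality holds for all such $q$, we construct a velocity field that admits two nonnegative solutions with the same datum, all continuous in time. The threshold was known for $s=1$, $\sigma=0$ and for parts of the Obukhov--Corrsin regime. Our result determines it for all these exponents.

The uniqueness proof assumes no sign, uses no flow of $u$, and reaches beyond the commutator estimates. The counterexamples all come from one recursive construction.
\end{abstract}

\section{Introduction}

We ask how much regularity, shared between the velocity and the density, is needed for uniqueness in the \emph{incompressible transport equation}
\begin{equation}\label{TE}\tag{TE}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\dv u=0,\\
\rho(0,\cdot)=\rho_0,
\end{cases}
\qquad (t,x)\in[0,1]\times\T^d,\quad d\ge2.
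\end{equation}
A \emph{weak solution} is a distributional solution $\rho\in L^\infty_tL^1_x$ with $\rho u\in L^1_{t,x}$ and $\rho_0\in L^1$. We always use its representative that is weakly-$*$ continuous in time with values in measures. The solution is \emph{renormalized} if $\beta(\rho)$ is a weak solution with datum $\beta(\rho_0)$ for every $\beta\in C^2(\R)$ with $\beta,\beta',\beta''$ bounded.

\bigskip

One line of research puts a full derivative on the velocity and none on the density. For $u\in L^1_tW^{1,p}_x$ and $\rho\in L^\infty_tL^r_x$, DiPerna and Lions \cite{DL} proved uniqueness when $\frac1p+\frac1r\le1$. Bru\`e, Colombo and De Lellis \cite{BCD} showed that nonnegative solutions are unique when
\begin{equation}\label{BCD}
\frac1p+\frac{d-1}{dr}<1,
\end{equation}
and Bru\`e, Colombo and Kumar \cite{BCK} gave counterexamples under the opposite strict inequality. Very recently Colombo and Sorella \cite{CS} and Huysmans \cite{H} removed the sign assumption. They also covered equality in \eqref{BCD}, except for $(p,r)=(d,1)$.

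A second line comes from scalar turbulence, where the velocity has $s<1$ derivatives and the density compensates with $\sigma>0$ derivatives. The laws of Obukhov, Corrsin and Yaglom predict the threshold $s+2\sigma=1$. Above it, a commutator estimate gives uniqueness, provided $\frac1p+\frac2r\le1$ \cite{CET,Ey,DEIJ,DDII}.

\bigskip

We show that both are parts of one threshold, and we compute it. Let $W^{\alpha,m}$ be the Sobolev--Slobodeckij spaces, with $W^{0,m}=L^m$ and $W^{\alpha,\infty}=C^\alpha$ for $0<\alpha<1$. Define
\begin{equation}\label{Gamma}
\Gamma:=\max_{1-\frac1d\le q\le2}\Big\{s+q\sigma-1-d\Big(\frac1p+\frac qr-1\Big)_+\Big\}.
\end{equation}

\begin{theorem}\label{main}
Let $d\ge2$, $0<s\le1$, $0\le\sigma<1$ and $p,r\in[1,\infty]$.
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma>0$ and $u\in L^1_tW^{s,p}_x$ is divergence-free, then weak solutions of \eqref{TE} in $L^\infty_tW^{\sigma,r}_x$, of any sign, are renormalized and are determined by their initial datum.
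\item If $\Gamma<0$, there are a divergence-free $u\in C([0,1];W^{s,p})$ and a nonnegative weak solution $\rho\in C([0,1];W^{\sigma,r})$ with $\rho(0)\equiv1$ and $\rho(1)\not\equiv1$. Since the constant $1$ is also a solution, uniqueness fails.
\end{enumerate}
\end{theorem}

\begin{remark}[The threshold in explicit form]
If $r<\infty$ and $\sigma r\le d$, the maximum in \eqref{Gamma} is attained at the point of $[1-\frac1d,2]$ nearest to $r(1-\frac1p)$. The condition $\Gamma>0$ then reads as follows.
\[
\begin{array}{l|l}
\text{integrability}&\text{uniqueness condition}\\[2pt]\hline\\[-9pt]
\frac1p+\frac2r\le1& s+2\sigma>1\\[5pt]
\frac1p+\frac{d-1}{dr}\le1\le\frac1p+\frac2r& s+\sigma r\big(1-\frac1p\big)>1\\[5pt]
1\le\frac1p+\frac{d-1}{dr}& s+\frac{d-1}d\sigma>1+d\big(\frac1p+\frac{d-1}{dr}-1\big)
\end{array}
\]
In the remaining cases the maximum is attained at $q=2$. For example, if $r=1$ and $p\ge d$, the threshold is $s+\sigma(1-\frac1p)=1$. The DiPerna--Lions commutator combined with the Sobolev embedding needs $s+\sigma>1+\frac dp$ there.
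\end{remark}

Part (i) follows from a criterion that also covers a part of the borderline $\Gamma=0$. Write
\[
[f]_{\alpha,m}:=\sup_{h\neq0}|h|^{-\alpha}\|f(\cdot+h)-f\|_{L^m}.
\]

\begin{theorem}\label{crit}
Let $0<s\le1$, $0\le\sigma<1$, $p,r\in[1,\infty]$ and $q\in(1-\frac1d,2]$ satisfy
\[
s+q\sigma=1,\qquad \frac1p+\frac qr\le1 .
\]
Let $u$ be divergence-free with $\|u(t)\|_{L^p}+[u(t)]_{s,p}\in L^1(0,1)$. Consider the functions $\rho$ such that $\|\rho(t)\|_{L^r}+[\rho(t)]_{\sigma,r}\in L^\infty(0,1)$ and
\begin{equation}\label{littleo}
\|\rho(t,\cdot+h)-\rho(t)\|_{L^r}=o(|h|^\sigma)\quad\text{as }h\to0,\text{ for a.e. }t .
\end{equation}
Then $\rho u\in L^1_{t,x}$, and weak solutions in this class are renormalized and unique.
\end{theorem}

\begin{remark}[Scope]
Condition \eqref{littleo} holds in $W^{\sigma,r}$ when $r<\infty$. So for $s=1$, $\sigma=0$ and $r<\infty$, Theorem \ref{crit} gives another proof of uniqueness for signed solutions in the open range \eqref{BCD}, and Theorem \ref{main}(ii) recovers the range of nonuniqueness of \cite{BCK}. We do not settle the whole borderline $\Gamma=0$. In particular, we do not reach the endpoint $q=1-\frac1d$, which \cite{CS,H} treat when $s=1$, $\sigma=0$.
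\end{remark}

\subsection{Uniqueness beyond commutator estimates}

The mollification argument bounds the renormalization defect by $|h|^{-1}\int|\delta_hu|\,|\delta_h\rho|^q$, where $\delta_h$ is the increment. The case $q=1$ is the commutator of \cite{DL}, and $q=2$ is that of \cite{CET}. See \cite{AW} for renormalization in Besov spaces by this method. Theorem \ref{crit} says that every exponent $q>1-\frac1d$ up to $2$ is admissible.

Exponents below $1$ have so far been reached only when $u$ has a full derivative. The arguments of \cite{CC,BCD,CS} compare trajectories with the regular Lagrangian flow, through asymmetric versions of the Lusin--Lipschitz estimates of \cite{CDL}. The argument of \cite{H} is Eulerian and requires $(M\rho)^{1-1/d}|\nabla u|\in L^1$, where $M$ is the maximal function. When $s<1$ there is no such flow, and the strain at scale $\ell$ diverges as $\ell\to0$. The smallness has to come from the oscillation of $\rho$ at every scale.

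\subsection{Constructions of nonunique solutions}

For $s=1$, the first counterexamples used convex integration \cite{MS,MSa}; see also \cite{CCK}. The sharp range was obtained in \cite{BCK} by a recursive construction that builds on \cite{K}. It moves concentrated cubes of mass one group at a time, and its densities are sums of multiples of indicator functions.

For $s<1$, Depauw \cite{D} gave an example with bounded density. In H\"older spaces the line $s+2\sigma=1$ was reached in \cite{CCS,EL} with bounds on the density that are integrated in time. It was reached with bounds uniform in time for $s<\frac13$ in \cite{BSW}, following \cite{AV}. Some intermittent exponents are treated in \cite{HR}. These five papers study the limit of vanishing diffusivity, about which we make no claim.

\subsection{Our approach}

The uniqueness proof rests on two ideas.
\begin{enumerate}[label=(\arabic*)]
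\item \emph{Sorting the eddies.} We write $u$ as a sum of localized divergence-free fields. One of them is \emph{heavy} if the oscillation of $\rho$ on its support carries more mass than a cell of the mollification scale has volume. Light fields are estimated directly. Heavy fields are so rare that they transport a Lipschitz test function, once that function is flattened on a small set of its values. The flattening is a form of Huysmans' selection of good radii \cite{H}.
\item \emph{Excursions.} We follow the mollified density along the mollified flow. While its local oscillation is small, we use the quadratic cancellation behind Yaglom's law. Each time interval of large oscillation is treated as a whole, by (1).
\end{enumerate}

The counterexamples take from \cite{K,BCK} the rigid translation of blobs and the asynchronous scheduling. The new ingredient is a way to move mass through a nonconstant density without distorting it. Smaller copies of the construction first dig corridors in which the density is constant, and the velocity is supported in these corridors. Consequently no derivative of a flow map needs to be estimated.

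\subsection{Motivation from turbulence and active scalars}

A turbulent scalar is intermittent: its regularity depends on the exponent $r$ with which it is measured \cite{Ey,DDII}. Theorem \ref{main} says which of these measurements rule out anomalous behaviour. Part (i) also applies to nonlinear equations. For the surface quasi-geostrophic equation on $\T^2$, the velocity is a Riesz transform of $\rho$, so $(s,p)=(\sigma,r)$. Taking $q=r-1$ shows that weak solutions in $L^\infty_tW^{\sigma,r}_x$ are renormalized whenever $\frac32\le r\le3$ and $\sigma r>1$.

\subsection{Structure of the paper}

Section \ref{sec:heur} explains the exponent $\Gamma$. Section \ref{sec:uniq} proves Theorem \ref{crit}. Section \ref{sec:constr} constructs the counterexamples from a building block, and Section \ref{sec:proof} completes the proof of Theorem \ref{main}. The building block is constructed in Section \ref{sec:block}.

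\section{The sharp range: heuristic}\label{sec:heur}

Suppose that the motion at scale $\ell$ occupies a volume $\ell^\nu$, with $0\le\nu\le d$. The norms then allow density fluctuations of size $\theta=\ell^{\sigma-\nu/r}$ and strain rates $\ell^{s-1-\nu/p}$. The volume stirred per unit time is $\Phi=\ell^{s-1+\nu/p'}$, where $p'$ is the conjugate exponent.

If $\theta\le1$, a change of order one in $\rho$ needs a flux of variance $\Phi\theta^2\gtrsim1$. If $\theta=k^d\ge1$, a blob of size $\ell$ holds the mass of a cell of side $k\ell$ and crosses that cell in $k$ steps. Serving every cell needs $\Phi\gtrsim k^{1-d}$, that is, $\Phi\theta^{1-1/d}\gtrsim1$. We therefore expect nonuniqueness when
\[
E(\nu):=s-1+\frac\nu{p'}+\max\Big\{2\Big(\sigma-\frac\nu r\Big),\Big(1-\frac1d\Big)\Big(\sigma-\frac\nu r\Big)\Big\}
\]
is negative for some $\nu$. The proofs use only the following elementary lemma from this discussion.

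\begin{lemma}\label{cases}
We have $\Gamma=\min_{[0,d]}E$. If $\Gamma<0$, then one of the following holds.
\begin{enumerate}[label=(\Roman*)]
\item For some $\nu\in[0,d]$, the number $\alpha:=\sigma-\nu/r$ satisfies $\alpha\ge0$ and $s-1+\nu/p'+2\alpha<0$.
\item The number $D:=\sigma+d/r'$ satisfies $D<d$ and $(1-\frac1d)D<\frac dp-s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $s-1+\nu/p'+q(\sigma-\nu/r)$ is affine in each of $\nu\in[0,d]$ and $q\in[1-\frac1d,2]$. Its minimum in $\nu$ is the expression in \eqref{Gamma}, and its maximum in $q$ is $E(\nu)$. The minimax theorem gives the first claim.

Let $E(\nu)<0$. If $\sigma\ge\nu/r$, then (I) holds. Otherwise $\sigma r<\nu\le d$, and $E$ is affine on $[\sigma r,d]$. So either $E(\sigma r)<0$, which is (I) with $\alpha=0$, or $E(d)=s-\frac dp+(1-\frac1d)D<0$, which is (II).
\end{proof}

\section{Uniqueness}\label{sec:uniq}

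In this section we assume the hypotheses of Theorem \ref{crit}, and we view functions on $\T^d$ as periodic functions on $\R^d$. Fix an even mollifier $\varphi\in C^\infty_c(B_1)$ and write $f_\ell=f*\varphi_\ell$. Set $\Lambda=10d$.

\subsection{Local oscillations}

Let $K(x)=c\,e^{-|x|}$ have integral $1$, let $K_\ell=\ell^{-d}K(\cdot/\ell)$, and define
\[
\osc_\ell f(x):=\inf_{a}\int_{\R^d}K_\ell(x-y)\,|f(y)-a|\,dy ,
\]
where $a$ ranges over constants. If $f$ is a measure, we use the total variation of $f-a$. The following properties follow directly from the definition:
\begin{align}
&\osc_\ell f(x')\le e^{|x-x'|/\ell}\osc_\ell f(x),\label{O1}\\
&\ell^{-d}\int_{B(x,R\ell)}|f-f_\ell(x)|+\ell|\nabla f_\ell(x)|\le C_R\osc_\ell f(x),\label{O2}\\
&\osc_\ell f\le(L/\ell)^d\osc_Lf\quad\text{for }\ell\le L,\label{O3}\\
&\|\osc_\ell f\|_{L^m}\le\int K(h)\,\|f(\cdot+\ell h)-f\|_{L^m}\,dh.\label{O4}
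\end{align}
Let $L$ be a negative power of two. For $j\ge0$ put
\[
\ell_j=2^{-j}L,\qquad \omega_j=\ell_j^{-1}\osc_{\ell_j}u,\qquad\theta_j=\osc_{\ell_j}\rho .
\]
By \eqref{O1}, sums of products of these functions over the lattice $\ell_j\Z^d$ are comparable to integrals. We use this without comment.

The assumption $q>1-\frac1d$ means that $\kappa:=\min\{1,1-d(1-q)\}$ is positive. We have
\begin{align}
2^{-j}\theta&\lesssim2^{-\kappa j}\theta^q&&\text{if }1\le\theta\lesssim2^{jd},\label{light}\\
2^{j(d-1)}&\le2^{-\kappa j}\theta^q&&\text{if }\theta\ge2^{jd}.\label{heavy}
\end{align}
The error terms below are controlled by
\[
m_L:=\sum_{j\ge0}(j+1)^3\,\omega_j\big(2^{-\kappa j}\theta_j^q+2^{-j}\theta_0^q\big),\qquad
\widetilde m_L:=\sum_{j\ge0}\ell_j\omega_j\theta_j .
\]

\begin{lemma}\label{small}
We have $\rho u\in L^1_{t,x}$. As $L\to0$, the functions $\rho(u-u_L)$, $m_L$ and $\widetilde m_L$ tend to $0$ in $L^1_{t,x}$.
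\end{lemma}

\begin{proof}
We first find $\tilde p,\tilde r$ and $\varepsilon>0$ such that
\[
\frac1{\tilde p}+\frac1{\tilde r}\le1,\qquad \rho\in L^\infty_tL^{\tilde r}_x,\qquad\|u\|_{L^{\tilde p}}+[u]_{\varepsilon,\tilde p}\in L^1_t .
\]
If $\gamma:=\frac1p+\frac1r-1\le0$, take $\tilde p=p$ and $\tilde r=r$. Otherwise $q<1$, and $\gamma\le\frac{1-q}r<\frac1d\le\frac{s+\sigma}d$. In that case take $\frac1{\tilde p}=\frac1p-\frac{\gamma s}{s+\sigma}$ and $\frac1{\tilde r}=\frac1r-\frac{\gamma\sigma}{s+\sigma}$, and use the subcritical Besov embeddings. H\"older's inequality and \eqref{O4} now give every claim except the one on $m_L$.

Let $\epsilon(t,\ell)=\ell^{-\sigma}\|\osc_\ell\rho(t)\|_{L^r}$. By \eqref{O4} and \eqref{littleo}, this is bounded and tends to $0$ with $\ell$ for a.e.\ $t$. Also $\|\omega_j\|_{L^p}\lesssim\ell_j^{s-1}[u]_{s,p}$. Since $\frac1p+\frac qr\le1$ and $s+q\sigma=1$,
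\[
\int_{\T^d}m_L\,dx\lesssim[u(t)]_{s,p}\sum_{j\ge0}(j+1)^3\big(2^{-\kappa j}\epsilon(t,\ell_j)^q+2^{-sj}\epsilon(t,L)^q\big).
\]
Dominated convergence concludes the proof.
\end{proof}

\subsection{Decomposition of the velocity field}

We have $\varphi-\varphi_2=\dv Z$, where $Z(x)=\int_1^2x\,\varphi_\lambda(x)\,\frac{d\lambda}\lambda$ is smooth, odd and compactly supported. For $j\ge1$ let $Z_j=\ell_j^{1-d}Z(\cdot/\ell_j)$, and consider the antisymmetric matrix
\[
\Psi_j^{ab}=Z_j^b*u^a-Z_j^a*u^b .
\]
Since $\dv u=0$, we have $\dv\Psi_j=u_{\ell_j}-u_{\ell_{j-1}}$. Since $\int Z=0$, we have $|\nabla^n\Psi_j|\lesssim\ell_j^{2-n}\omega_j$ for $n\le2$.

Take a standard partition of unity $(\chi_{j,z})_{z\in\ell_j\Z^d}$ at scale $\ell_j$ and set $w_{j,z}=\dv(\chi_{j,z}\Psi_j)$. These fields are divergence-free and supported in $B(z,d\ell_j)$. They satisfy
\begin{equation}\label{atoms}
u_{\ell_J}-u_L=\sum_{j=1}^J\sum_zw_{j,z},\qquad|w_{j,z}|+\ell_j|\nabla w_{j,z}|\lesssim\ell_j\,\omega_j(z).
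\end{equation}
For Lipschitz $\psi$ we have $\int w_{j,z}\cdot\nabla\psi=0$. We may therefore subtract a constant from $\rho$ and use \eqref{O2} to get
\begin{equation}\label{atomflux}
\Big|\int\rho\,w_{j,z}\cdot\nabla\psi\Big|\lesssim\ell_j^{d+1}\omega_j(z)\,\theta_j(z)\,\|\nabla\psi\|_{L^\infty(\supp w_{j,z})}.
\end{equation}

From now on $\rho$ is a weak solution. Put $V=u_L*\varphi_L$ and $R=(\rho u)_L-\rho_LV$, so that
\begin{equation}\label{mollified}
(\partial_t+V\cdot\nabla)\rho_L=-\dv R .
\end{equation}

\begin{lemma}\label{comm}
For a.e.\ $t$ and every Lipschitz function $H$ on $\T^d$,
\[
\Big|\int_{\T^d}R\cdot\nabla H\Big|\lesssim\sum_{j\ge0}\int_{\T^d}\ell_j\,\omega_j(x)\,\theta_j(x)\,\|\nabla H\|_{L^\infty(B(x,\Lambda L))}\,dx .
\]
\end{lemma}

\begin{proof}
Write $R=R_0+(\rho(u-u_L))_L$, where
\[
R_0(x)=\int\varphi_L(x-y)\big(\rho(y)-\rho_L(x)\big)\big(u_L(y)-u_L(x)\big)\,dy .
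\]
By \eqref{O2}, $|R_0|\lesssim L\omega_0\theta_0$, which gives the term $j=0$. The other part contributes $\int\rho(u-u_L)\cdot\nabla H_L$. We expand it by \eqref{atoms} and apply \eqref{atomflux}.
\end{proof}

\subsection{A Lipschitz test function}

The next lemma is independent of $\rho$. Its point is that the bounds do not involve the Lipschitz constant of $v$.

\begin{lemma}\label{test}
There is $c_0=c_0(d)\in(0,1)$ with the following property. Let $v=\sum_{j=0}^Jv_j$ be a vector field on $[t_0,t_1]\times\R^d$, and let $\mu_j(t)$ be nonnegative measures such that
\[
|v_j(t,x)|+2^{-j}|\nabla v_j(t,x)|\le\mu_j(t)\big(B(x,\Lambda2^{-j})\big),\qquad
W:=\sum_j(j+1)^3\int_{t_0}^{t_1}\mu_j(t)(\R^d)\,dt\le c_0 .
\]
Then for every $1$-Lipschitz $\psi_0$ supported in $B_1$ there is a solution $\psi$ of $\partial_t\psi+v\cdot\nabla\psi=0$ such that, for all $t$,
\[
\supp\psi(t)\subset B_2,\qquad\Lip\psi(t)\le e,\qquad\|\psi(t)-\psi_0\|_{L^\infty}\lesssim W .
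\]
\end{lemma}

\begin{proof}
The field $v$ belongs to $L^1_tW^{1,\infty}_x$. Its flow $Y_t$, with $Y_{t_0}=\mathrm{id}$, is bi-Lipschitz and satisfies $|Y_tx-x|\le W$.

Let $\lambda_i=\Lambda2^{-i}$. To estimate $v_j(y)-v_j(x)$ we use the gradient bound if $|y-x|\le\lambda_j$, and the bound on $|v_j|$ otherwise. This gives $|v(t,y)-v(t,x)|\le g(t,x)|y-x|$ for all $x,y$, where
\[
g(t,x)=C\sum_j\Big(\mu_j(t)(\R^d)+\sum_{i=0}^j2^i\mu_j(t)\big(B(x,2\lambda_i)\big)\Big).
\]
Set $G(t,x)=\int_{t_0}^tg(\tau,Y_\tau x)\,d\tau$. By Gr\"onwall's inequality,
\begin{equation}\label{bilip}
G(t,x)\le1\quad\Longrightarrow\quad e^{-1}|y-x|\le|Y_ty-Y_tx|\le e|y-x|\quad\text{for all }y .
\end{equation}

\textbf{Step 1: the bad set has small length.} Let $\mathcal B=\{x:G(t_1,x)>1\}$. For $x\in\mathcal B$ choose $\tau(x)$ with $G(\tau(x),x)=1$. If $c_0$ is small, the terms $\mu_j(t)(\R^d)$ contribute at most $\frac12$ to $G$. Since $\sum_j\sum_{i\le j}(j+1)^{-3}<\infty$, there are $i\le j$ with
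\[
2^i\int_{t_0}^{\tau(x)}\mu_j(t)\big(B(Y_tx,2\lambda_i)\big)\,dt\gtrsim(j+1)^{-3}.
\]
With $\lambda(x)=2\lambda_i$ and $\mu=\sum_j(j+1)^3\mu_j$, this implies
\begin{equation}\label{charge}
\lambda(x)\lesssim\int_{t_0}^{\tau(x)}\mu(t)\big(B(Y_tx,\lambda(x))\big)\,dt .
\end{equation}
Vitali's lemma gives disjoint balls $B(x_n,3\lambda(x_n))$ whose fivefold enlargements cover $\mathcal B$. By \eqref{bilip} and $e<3$, the space-time tubes
\[
\{(t,y):t\le\tau(x_n),\ |y-Y_tx_n|<\lambda(x_n)\}
\]
are disjoint. Summing \eqref{charge} gives $\sum_n\lambda(x_n)\lesssim W$. Hence $\psi_0(\mathcal B)$ lies in an open set $O\subset\R$ with $|O|\lesssim W$.

\textbf{Step 2: flattening.} Let $F(a)=\int_0^a\mathbf 1_{\R\setminus O}$ and $\psi(t)=F\circ\psi_0\circ Y_t^{-1}$. This function is Lipschitz in space and is transported by $v$. It is supported in $B_2$ and lies within $|O|+W$ of $\psi_0$. If $x\in\mathcal B$, then $\psi(t)$ is constant near $Y_tx$. If $x\notin\mathcal B$, its pointwise Lipschitz constant at $Y_tx$ is at most $e$, by \eqref{bilip}. So $|\nabla\psi(t)|\le e$ almost everywhere.
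\end{proof}

\subsection{Excursions of large oscillation}

\begin{lemma}\label{exc}
Let $X$ be a trajectory of $V$. Assume that $\theta_0(t,X(t))\ge1$ for $t_0<t<t_1$, and that $\theta_0(t,X(t))\le2$ for $t=t_0,t_1$. Then $\Delta:=\rho_L(t_1,X(t_1))-\rho_L(t_0,X(t_0))$ satisfies
\[
\min\{1,|\Delta|\}\lesssim\mathcal C:=\int_{t_0}^{t_1}L^{-d}\int_{B(X(t),\Lambda L)}m_L\,dy\,dt .
\]
\end{lemma}

\begin{proof}
We may assume that $\mathcal C$ is smaller than a fixed constant. Write the space variable as $X(t)+Lx$ and replace $u$ by $(u-\dot X)/L$. This preserves the equation and the values of $\omega_j$ and $\theta_j$. So we may assume that $L=1$, $X\equiv0$ and $V(t,0)=0$. The lattice points $z$ now move in time, which plays no role.

By \eqref{O2}, $|u_L|+|\nabla u_L|\lesssim\omega_0(t,0)$ on $B_3$. Let $v_0$ be $u_L$ times a cutoff that equals $1$ on $B_2$ and is supported in $B_3$. Let $\mu_0=C\omega_0(t,0)\delta_0$.

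Fix $J$, and consider the fields $w_{j,z}$ with $1\le j\le J$ whose support meets $B_2$. Call $w_{j,z}$ \emph{heavy} at time $t$ if $\theta_j(t,z)>2^{jd}$, and \emph{light} otherwise. Put
\[
v_j=\sum_{z\text{ heavy}}w_{j,z},\qquad\mu_j=C\sum_{z\text{ heavy}}2^{-j}\omega_j(z)\,\delta_z .
\]
By \eqref{heavy},
\[
\mu_j(\R^d)\lesssim2^{-\kappa j}\sum_z2^{-jd}\omega_j(z)\theta_j(z)^q .
\]
Also $\omega_0(t,0)\le\omega_0(t,0)\theta_0(t,0)^q$. Hence $W\lesssim\mathcal C$, uniformly in $J$, and Lemma \ref{test} applies to a multiple of $\varphi$. We obtain a function $\psi$ transported by $v$ and supported in $B_2$, with $\Lip\psi(t)\lesssim1$ and $\|\psi(t)-\varphi\|_{L^\infty}\lesssim\mathcal C$.

Let $a=\rho_L(t_0,0)$, and test the equation for $\rho-a$ with $\psi$. This is justified by mollifying $\psi$ in space, because $\rho u\in L^1$ and $v\in L^1_tL^\infty_x$. On $B_2$, the field $u-v$ is the sum of the light fields and of $u-u_{\ell_J}$. Therefore
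\begin{equation}\label{tested}
\Big[\int(\rho(t)-a)\,\psi(t)\Big]_{t_0}^{t_1}=\int_{t_0}^{t_1}\sum_{\text{light}}\int\rho\,w_{j,z}\cdot\nabla\psi\,dx\,dt+o(1)\qquad\text{as }J\to\infty,
\end{equation}
where we used Lemma \ref{small}.

By \eqref{O1} we have $\theta_0\gtrsim1$ on $B_\Lambda$. For a light field we thus get
\[
2^{-j}\theta_j\lesssim2^{-\kappa j}\theta_j^q+2^{-j}\theta_0^q ,
\]
by \eqref{light} if $\theta_j\ge1$ and trivially otherwise. By \eqref{atomflux}, the right side of \eqref{tested} is $O(\mathcal C)+o(1)$.

At the times $t_0$ and $t_1$, the mass of $|\rho-a|$ in $B_2$ is $O(1+|\Delta|)$, by \eqref{O2} and $\theta_0\le2$. So the left side of \eqref{tested} equals $\Delta+O(\mathcal C(1+|\Delta|))$. Letting $J\to\infty$ gives $|\Delta|\lesssim\mathcal C(1+|\Delta|)$. Since $\mathcal C$ is small, $|\Delta|\lesssim\mathcal C$.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}

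Fix $\beta$ as in the definition of renormalization, and fix $\zeta\in C^1_c([0,1)\times\T^d)$. Constants may depend on both. Choose $T<1$ beyond the support of $\zeta$ with $\rho(T)\in L^1$. Write $D_t=\partial_t+V\cdot\nabla$. As $L\to0$,
\[
I_L:=\int_0^T\!\!\int\zeta\,D_t\beta(\rho_L)\ \longrightarrow\ -\int\zeta(0)\beta(\rho_0)-\int_0^T\!\!\int\beta(\rho)(\partial_t\zeta+u\cdot\nabla\zeta).
\]
We must show that $I_L\to0$. Let $\eta(\theta)=\int_1^2\mathbf 1_{\{\theta\le a\}}\,da$. Split $I_L=I_L'+I_L''$ by inserting the factors $\eta(\theta_0)$ and $1-\eta(\theta_0)$.

\textbf{Step 1: small oscillation.} By \eqref{mollified}, $I_L'=\iint R\cdot\nabla H$ with $H=\zeta\,\eta(\theta_0)\,\beta'(\rho_L)$. By \eqref{O1} and \eqref{O2},
\[
\|\nabla H\|_{L^\infty(B(x,\Lambda L))}\lesssim1+L^{-1}\theta_0(x)\,\mathbf 1_{\{\theta_0(x)\le C\}} .
\]
Where $\theta_0\le C$, we have $\theta_j\lesssim2^{jd}$ by \eqref{O3}, and therefore
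\[
2^{-j}\theta_j\theta_0\lesssim2^{-\kappa j}\theta_j^q+2^{-j}\theta_0^q .
\]
For $\theta_j\ge1$ this is \eqref{light}. For $\theta_j\le1$ it follows from $\theta_j\theta_0\le\theta_j^2+\theta_0^2$ and $q\le2$. Lemmas \ref{comm} and \ref{small} give $|I_L'|\lesssim\iint(\widetilde m_L+m_L)\to0$.

\textbf{Step 2: large oscillation.} Let $X_t$ be the flow of $V$, which preserves volume, and let $y_x(t)=\beta(\rho_L(t,X_tx))$. Then
\[
I_L''=\int_1^2\!\int_{\T^d}\int_{\{t\in(0,T):\ \theta_0(t,X_tx)>a\}}\zeta(t,X_tx)\,y_x'(t)\,dt\,dx\,da .
\]
The function $t\mapsto\theta_0(t,X_tx)$ is lower semicontinuous. Indeed, $\rho$ is weakly-$*$ continuous, and the infimum in the definition of $\osc_L$ can be restricted to a bounded set of constants. So the inner domain of integration is open. On a component $(t_0,t_1)$, integration by parts bounds the integral by
\[
C|y_x(t_1)-y_x(t_0)|+C\int_{t_0}^{t_1}|D_t\zeta|(t,X_tx)\,dt .
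\]
Lemma \ref{exc} applies to the component, unless $t_0=0$ and $\theta_0(0,x)>1$, or $t_1=T$ and $\theta_0(T,X_Tx)>1$. In those cases we use the boundedness of $\beta$. Summing over the components and integrating in $x$ and $a$ gives
\[
|I_L''|\lesssim\iint m_L+\iint(1+|V|)\mathbf 1_{\{\theta_0>1\}}+\big|\{\theta_0(0,\cdot)>1\}\big|+\big|\{\theta_0(T,\cdot)>1\}\big| .
\]
By \eqref{O4}, $\theta_0(t,\cdot)\to0$ in $L^1$ whenever $\rho(t)\in L^1$. Also $V\to u$ in $L^1_{t,x}$. Hence $I_L''\to0$, and $\rho$ is renormalized.

\textbf{Step 3: uniqueness.} The class in Theorem \ref{crit} is linear, so we may assume $\rho_0=0$. Taking $\beta(a)=a^2/(1+a^2)$ gives $\int\beta(\rho(t))=0$ for a.e.\ $t$. Thus $\rho=0$. \qed

\section{Construction of the velocity field and the density}\label{sec:constr}

\subsection{Tasks and their refinement}

For a cube $Q$, let $Q^*$ be the concentric cube with three times the side. A \emph{state} is a nonnegative Lipschitz function on $\T^d$.

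A \emph{task} of amplitude $\theta$ and size $\ell\le\frac1{10}$ consists of a cube $Q$ of side $\ell$, a state $B$, and nonnegative functions $f^-,f^+$ supported in $Q$, such that
\begin{equation}\label{task}
\int f^-=\int f^+,\qquad f^-\le B,\qquad\Lip f^\pm\le\frac\theta\ell,\qquad\Lip(B|_{Q^*})\le\frac\theta\ell .
\end{equation}
The task is to pass from $B$ to $B-f^-+f^+$. Linear interpolation in time between these two states solves \eqref{TE} with zero velocity and a source term. We remove the source by repeatedly replacing tasks with two kinds of operations.
\begin{itemize}
\item A \emph{layer} is a finite, possibly empty, family of tasks with the same state and disjoint cubes $Q^*$. They can be performed in any order, or simultaneously.
\item A \emph{move} is a smooth divergence-free field, vanishing near the ends of its time interval, together with an exact nonnegative solution. This solution is the sum of a stationary Lipschitz function and a smooth function.
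\end{itemize}

The building block is the following proposition, proved in Section \ref{sec:block}. Implicit constants do not depend on $n,A,k$. Constants written $C_b$ may depend on $b$.

\begin{proposition}\label{block}
There are dimensional constants $C_0,C_1\ge2$ with the following property. Let $b=2^{-n}$ with $n$ large, and let $A\in[b,1]$ and $k\ge1$ be powers of two. Given a task \eqref{task}, set $\delta=b\ell/k$. One can pass from $B$ to $B-f^-+f^+$ by a finite sequence of moves and layers, whose tasks we call \emph{children}. The velocities and the enlarged cubes of the children lie in $Q^*$, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item For each $0\le i\le\log_2k$ there are $\lesssim nA^{-2}b^{-d}$ children of amplitude $C_1A2^{id}\theta$ and size $C_02^{-i}b\ell$. All other children have amplitude $C_1A\theta$ and size $C_0\delta$, and their number is $\lesssim nA^{-2}b^{-d}k$.

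If $k=1$, there are $\lesssim nA^{-2}$ layers, each with $\lesssim b^{-d}$ children, and the order of layers and moves depends only on $n$ and $A$.
\item There are $\lesssim nA^{-2}$ moves. A move can be performed in any time $\tau>0$. Its velocity then satisfies $|u|+\delta|\nabla u|\lesssim\ell/\tau$ and $|\supp u(t)|\lesssim b^{-d}\delta^d$.
\item Every intermediate state $S$, including those obtained by linear interpolation in the children, is nonnegative and satisfies
\[
\|S-B\|_{L^r}+\delta\|\nabla(S-B)\|_{L^r}\le C_b\,\theta k^d\delta^{d/r},\qquad\|S-B\|_{L^\infty}\lesssim\theta k^d .
\]
When a child of amplitude $\theta'$ starts, $|S-B|\lesssim\theta+\theta'$ on its enlarged cube.
\end{enumerate}
\end{proposition}

\subsection{The iteration}

Generation $0$ is a single task on the time interval $[0,1]$. It has size $\frac1{10}$, constant state $B$ equal to its amplitude, and $f^+\ne f^-$. Generation $g+1$ consists of the children of generation $g$. The time interval of each task is divided among its moves and its children, in the order given by Proposition \ref{block}. Tasks of one generation that share a time interval form a \emph{batch}, and their enlarged cubes will be disjoint.

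Define $(\rho^g,u^g)$ as follows. Perform the moves of all tasks of generations less than $g$. On the interval of each batch of generation $g$, interpolate linearly and set the velocity to zero. Then $\rho^g\in C_tW^{\sigma,r}_x$ is nonnegative, $u^g$ is smooth, and $\rho^g(0)$ and $\rho^g(1)$ do not depend on $g$.

The differences between steps $g+1$ and $g$ vanish outside the intervals of the batches of generation $g$. Consider such a batch, with at most $N_*$ tasks of amplitude $\theta$ and size $\ell$, whose moves last at least $\tau$. We use the interpolation inequality
\[
\|f\|_{W^{\alpha,m}}\lesssim\delta^{-\alpha}\big(\|f\|_{L^m}+\delta\|\nabla f\|_{L^m}\big),\qquad 0\le\alpha\le1,\quad\delta\le1 .
\]
Together with (b) and (c), it gives on the interval of the batch
\begin{align}
\|\rho^{g+1}-\rho^g\|_{W^{\sigma,r}}&\le C_b\,\theta k^d\delta^{-\sigma}(N_*\delta^d)^{1/r},\label{incrho}\\
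\|u^{g+1}-u^g\|_{W^{s,p}}&\le C_b\,\frac\ell\tau\,\delta^{-s}(N_*\delta^d)^{1/p}.\label{incu}
\end{align}

\begin{lemma}\label{limit}
Assume that
\begin{enumerate}[label=(H\arabic*)]
\item the right sides of \eqref{incrho} and \eqref{incu} decay geometrically in $g$, uniformly over batches;
\item the sum of $\theta\ell^{d+1}$ over all tasks of all generations is finite;
\item $\sup_g\|\rho^gu^g\|_{L^1_{t,x}}<\infty$.
\end{enumerate}
Then $(\rho^g,u^g)$ converges in $C_tW^{\sigma,r}_x\times C_tW^{s,p}_x$ to a pair $(\rho,u)$ that solves \eqref{TE}. Moreover $\rho\ge0$, $\rho(0)=B$ and $\rho(1)=B-f^-+f^+$.
\end{lemma}

\begin{proof}
Convergence follows from (H1). Let $\mathcal T_g$ be the union of the intervals of the moves of generations less than $g$. These sets increase with $g$. On $\mathcal T_g$ we have $(\rho^g,u^g)=(\rho,u)$, and outside it $u^g=0$. Hence $\rho^gu^g=\rho u\,\mathbf 1_{\mathcal T_g}$, and $u$ vanishes outside $\bigcup_g\mathcal T_g$. By (H3), $\rho u\in L^1$ and $\rho^gu^g\to\rho u$ in $L^1$. Finally,
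\[
\partial_t\rho^g+\dv(\rho^gu^g)=\sum_{\text{generation }g}\frac{\mathbf 1_I(t)}{|I|}(f^+-f^-),
\]
where $I$ is the interval of the task. Each $f^+-f^-$ has mean zero. So the right side, tested with a smooth $\psi$, is $\lesssim\|\nabla\psi\|_{L^\infty}\sum_{\text{generation }g}\theta\ell^{d+1}$. This tends to $0$ by (H2).
\end{proof}

\subsection{Small fluctuations}\label{sec:I}

Assume case (I) of Lemma \ref{cases}. Then $\alpha<\frac12$. Fix $\varepsilon\in(0,\frac14)$ with $E(\nu)+2\varepsilon<0$. For every task take $k=1$, and let $A$ be the power of two in $(\frac12b^{\alpha+\varepsilon},b^{\alpha+\varepsilon}]$. Set $N=\lceil b^{\nu-d}\rceil$. All tasks of generation $g$ then have the same amplitude $\theta^{(g)}$ and size $\ell^{(g)}$, with
\[
\theta^{(g+1)}=C_1A\,\theta^{(g)},\qquad\ell^{(g+1)}=C_0b\,\ell^{(g)} .
\]

We refine the tasks of a batch simultaneously. Each layer of each task is split into the same number $\lesssim b^{-d}/N$ of groups of at most $N$ children. Corresponding groups of the different tasks form one batch of the next generation. Thus a batch of generation $g$ has at most $N^g$ tasks, with disjoint enlarged cubes.

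Half of the time of a batch is shared equally among its moves, and the other half among the new batches. The durations $T_g$ of the batches therefore satisfy
\[
T_{g+1}\gtrsim n^{-1}A^2Nb^d\,T_g ,
\]
and the moves last at least $T_g/C_b$.

Since $Nb^d\simeq b^\nu$, passing from $g$ to $g+1$ multiplies the bounds \eqref{incrho} and \eqref{incu} by at most
\[
CAb^{-\sigma+\nu/r}\le Cb^\varepsilon\qquad\text{and}\qquad CnA^{-2}b^{1-s-\nu/p'}\le Cn\,b^{-E(\nu)-2\varepsilon},
\]
respectively. The sum of $\theta\ell^{d+1}$ over a generation is multiplied by at most
\[
CnA^{-2}b^{-d}\cdot Ab^{d+1}\le Cn\,b^{1-\alpha-\varepsilon}.
\]
For $n$ large these three factors, and also $C_1A$, are at most $\frac12$. This proves (H1) and (H2). By (c), $\|\rho^{g+1}-\rho^g\|_{L^\infty}\lesssim\theta^{(g)}$. So the $\rho^g$ are uniformly bounded, and (H3) follows.

\subsection{Concentrated fluctuations}\label{sec:II}

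Assume case (II) of Lemma \ref{cases}. Choose $D_1$ and $\gamma$ with
\[
D<D_1<d,\qquad1-\frac1d<\gamma<1,\qquad\gamma D_1<\frac dp-s .
\]
We take $A=1$ and perform the tasks one at a time, so $N_*=1$. Call $m=\theta\ell^d$ the \emph{mass} of a task. Call the task \emph{admissible} if $m\le\ell^{D_1}$. We choose the initial amplitude so small that the first task is admissible.

For an admissible task set $m'=C_1C_0^db^dm$. If $n$ is large, then $m'\le\frac12m$ and $m'\le(b\ell)^{D_1}$. So there is a power of two $k\ge1$ for which $\delta=b\ell/k$ satisfies
\begin{equation}\label{delta}
(m')^{1/D_1}\le\delta<2(m')^{1/D_1}.
\end{equation}
We refine the task with this $k$. By (a), every child has mass at most $m'$ and size at least $\delta$. Hence it is admissible, and the masses decay geometrically in $g$.

Also by (a), the sizes of the children add up to $\lesssim nb^{1-d}\ell$. So for $\gamma'\in\{\gamma,1\}$ and $n$ large,
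\begin{equation}\label{sum}
\sum_{\text{children}}\ell_{\rm child}\,m_{\rm child}^{\gamma'}\le Cn\,b^{1-d+d\gamma'}\,\ell m^{\gamma'}\le\tfrac12\,\ell m^{\gamma'} .
\end{equation}
This is where $\gamma>1-\frac1d$ is used. The case $\gamma'=1$ gives (H2).

The case $\gamma'=\gamma$ allows us to give every task a time interval of length $c_*\ell m^\gamma$, where $c_*$ is chosen so that the first interval has length $1$. The children use at most half of it, and the rest is shared equally among the moves. Since $\theta k^d=b^dm\delta^{-d}$, the bounds \eqref{incrho} and \eqref{incu} become, by \eqref{delta},
\[
C_b\,m\delta^{-D}\le C_b\,m^{1-D/D_1}\qquad\text{and}\qquad C_b\,m^{-\gamma}\delta^{d/p-s}\le C_b\,m^{(d/p-s)/D_1-\gamma}.
\]
Here $C_b$ may also depend on $c_*$. Both exponents of $m$ are positive, which proves (H1).

The amplitude of a child is at least twice that of its parent. The last statement of (c) therefore gives $B\lesssim\theta$ on $Q^*$ for every task. By (b) and (c), the moves of a task contribute at most $C_b\,\theta k^d\delta^d\ell\le C_b\,\theta\ell^{d+1}$ to $\iint|\rho^gu^g|$. Thus (H3) follows from (H2).

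\section{Proof of Theorem \ref{main}}\label{sec:proof}

Suppose that $\Gamma>0$. By continuity there is $q\in(1-\frac1d,2]$ with
\[
s+q\sigma-1>d\Big(\frac1p+\frac qr-1\Big)_+ .
\]
Set $\sigma_1=(1-s)/q$. If $\frac1p+\frac qr\le1$, let $r_1=r$. Otherwise define $r_1\in(r,\infty]$ by $\frac1p+\frac q{r_1}=1$. In both cases $\sigma-d(\frac1r-\frac1{r_1})>\sigma_1$. By the Besov embedding, $W^{\sigma,r}$ is continuously contained in $B^{\sigma_2}_{r_1,\infty}$ for some $\sigma_2\in(\sigma_1,1)$. So Theorem \ref{crit} applies with the exponents $(s,p,\sigma_1,r_1,q)$. This proves (i).

Suppose that $\Gamma<0$. By Lemma \ref{cases}, either Section \ref{sec:I} or Section \ref{sec:II} verifies the hypotheses of Lemma \ref{limit}. That lemma gives a nonnegative solution that starts from a positive constant and does not remain constant. Dividing $\rho$ by this constant proves (ii). \qed

\section{Building block}\label{sec:block}

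We prove Proposition \ref{block}. By scaling, assume that $\theta=\ell=1$ and $Q=[0,1]^d$. Then $\delta=b/k$ and $0\le f^\pm\le1$. Distances are measured in the maximum norm.

The \emph{sites} are the centers $z$ of the $b^{-d}$ dyadic subcubes of $Q$ of side $b$. Fix a smooth probability density $\zeta$ supported in $[-\frac18,\frac18]^d$, and put $\zeta_{z,\lambda}=\lambda^{-d}\zeta((\cdot-z)/\lambda)$.

Call a state \emph{tame} if it has the form
\[
B+a^+f^+-a^-f^-+g,\qquad a^\pm\in[0,1],\qquad|g|+b|\nabla g|\lesssim A .
\]
Since $A\ge b$, a tame state has Lipschitz constant $\lesssim A/b$ on $Q^*$. Its oscillation is $\lesssim A$ on subsets of $Q^*$ of diameter $\lesssim A$.

We repeatedly use the following observation. Let $(f_y^-,f_y^+)$ be pairs of nonnegative functions with equal integrals. Suppose that they are indexed by points $y$ at mutual distance $\gtrsim\lambda$, and are supported within distance $\lesssim\lambda$ of $y$. Suppose also that $\sum_yf_y^-$ is at most the current state. Then all the replacements $f_y^-\to f_y^+$ can be arranged in a bounded number of layers of tasks of size $C_0\lambda$, and the state stays nonnegative throughout. If $f^\pm_y$ and the current state have Lipschitz constants $\lesssim\theta'/\lambda$ near $y$, the task at $y$ may be given amplitude $C_1\theta'$. Here $C_0$ is fixed first and $C_1$ last; no bound on the states depends on $C_1$. Since $\lambda\le b$ below, the enlarged cubes lie in $Q^*$ for $n$ large.

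\medskip\noindent
\textbf{Step 1. Reduction to masses at the sites.} We perform $A^{-1}$ rounds, each of which replaces $Af^-$ by $Af^+$. Let $(\chi_z)$ be a partition of unity on $Q$, with $\chi_z$ supported within distance $b$ of $z$ and $|\nabla\chi_z|\lesssim1/b$. Put
\[
M^\pm_z=A\int f^\pm\chi_z\lesssim Ab^d .
\]
A round begins with the replacements $Af^-\chi_z\to M_z^-\zeta_{z,b}$. It ends with the replacements $M_z^+\zeta_{z,b}\to Af^+\chi_z$. These are children of the type $i=0$ in (a).

In between, the state is a fixed nonnegative function plus $\sum_zM_z\zeta_{z,b}$. We must change the array $(M_z)$ from $M^-$ to $M^+$. The two arrays have the same sum.

\medskip\noindent
\textbf{Step 2. Reduction to hops.} A \emph{hop} transfers a mass $c_z\in[0,M_z]$ from each site $z$ to the site $z+h\be$. Here $\be$ is a signed coordinate vector and $h\le A$ is a multiple of $b$. We also require that the sites with $c_z\ne0$ lie in the slabs
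\[
\{a+4lA\le x\cdot\be<a+(4l+1)A\},\qquad l\in\Z,
\]
for some $a\in\R$. The reverse of a hop is again a hop.

Take in turn each of the $nd$ binary digits that label the sites. Replace the masses at each pair of sites differing only in that digit by their average. This does not increase $\max M_z$, and at the end the array is constant.

Each averaging consists of two transfers, in opposite directions, over a dyadic distance $H\in[b,\frac12]$. If $H>A$, we divide a transfer into $H/A$ consecutive transfers of length $A$. We then divide each transfer into four to satisfy the slab condition.

In this way $\lesssim n/A$ hops take $M^-$ to the constant array. Applying the same procedure to $M^+$ and reversing it, we reach $M^+$. All masses remain $\lesssim Ab^d$, so the states between hops are tame.

\medskip\noindent
\textbf{Step 3. Execution of a hop.} A hop has four stages.

\emph{Loading.} For $i=1,\dots,\log_2k$ in turn, make the replacements
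\[
c_z\zeta_{z,2^{1-i}b}\to c_z\zeta_{z,2^{-i}b}.
\]
During the $i$th of these steps the Lipschitz constants are $\lesssim A2^{id}/(2^{-i}b)$. So these are children of type $i$. Afterwards the state is $P+\sum_zc_z\zeta_{z,\delta}$, where $P\ge0$ is tame. We call the bumps $c_z\zeta_{z,\delta}$ the \emph{cargo}.

\emph{Digging.} Consider the lines through the sites in direction $\be$. Intersect them with $Q$ and with the doubled slabs $\{a+4lA\le x\cdot\be\le a+(4l+2)A\}$. This gives segments $\Sigma$ of length at most $2A$. They are at mutual distance at least $b\ge\delta$, and they contain the paths $[z,z+h\be]$ of the cargo.

Let $\psi_\Sigma$ be a cutoff that equals $1$ within distance $\delta/4$ of $\Sigma$, is supported within distance $\delta/3$, and satisfies $|\nabla\psi_\Sigma|\lesssim1/\delta$. Let $P_\Sigma\ge0$ be the minimum of $P$ on $\supp\psi_\Sigma$. Since $P$ is tame, the nonnegative function $\psi_\Sigma(P-P_\Sigma)$ is $\lesssim A$ and has Lipschitz constant $\lesssim A/\delta$.

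Using a partition of unity in the variable $x\cdot\be$, split this function into nonnegative pieces $g_y$ with the same bounds. The pieces are indexed by $\delta$-spaced points $y\in\Sigma$ and are supported within distance $\lesssim\delta$ of $y$. Since $d\ge2$, there is a coordinate vector $\be'$ orthogonal to $\be$. Make the replacements
\begin{equation}\label{dig}
g_y\to\Big(\int g_y\Big)\,\zeta_{y+\delta\be'/2,\,\delta}.
\end{equation}
The new bumps are at distance at least $3\delta/8$ from every segment. Hence the state becomes $\widetilde P+\sum_zc_z\zeta_{z,\delta}$, where $\widetilde P\ge0$ equals the constant $P_\Sigma$ within distance $\delta/4$ of each $\Sigma$.

There are $\lesssim kb^{-d}$ replacements in \eqref{dig}. For $\lesssim b^{-d}$ of them the enlarged cube meets the cargo, and we give these the type $i=\log_2k$. Near the others the state has Lipschitz constant $\lesssim A/\delta$, so they have amplitude $C_1A$ and size $C_0\delta$.

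\emph{Moving.} We translate the cargo rigidly, as in \cite{K,BCK}. Let $\chi\in C_c^\infty((-\frac14,\frac14)^d)$ equal $1$ near $[-\frac18,\frac18]^d$. With $\Phi(x)=\chi(x)\,x\cdot\be'$, set
\[
w=(\be'\cdot\nabla\Phi)\,\be-(\be\cdot\nabla\Phi)\,\be' .
\]
This field is divergence-free and equals $\be$ on $\supp\zeta$. Let $\xi(t)$ increase smoothly from $0$ to $h$ in time $\tau$, be constant near both ends, and satisfy $|\xi'|\lesssim1/\tau$. Define
\[
u=\xi'(t)\sum_{z:\,c_z\neq0}w\Big(\frac{x-z-\xi(t)\be}\delta\Big),\qquad\rho=\widetilde P+\sum_zc_z\,\zeta_{z+\xi(t)\be,\,\delta}.
\]
The terms of $u$ have disjoint supports, and $\widetilde P$ is constant on each of them. On the cargo, $u=\xi'\be$. So $\rho$ solves the transport equation exactly.

\emph{Restoring.} Reverse the replacements \eqref{dig}. The type $i=\log_2k$ is now given to those near the new positions of the cargo. Then reverse the loading at the sites $z+h\be$. The final state is $P+\sum_zc_z\zeta_{z+h\be,b}$, which completes the hop.

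\medskip\noindent
\textbf{Step 4. Estimates.} There are $A^{-1}$ rounds and $\lesssim nA^{-2}$ hops in total. Each hop contains one move, $\lesssim b^{-d}$ children of each type $i$, and $\lesssim kb^{-d}$ other children. If $k=1$, it contains a bounded number of layers. We keep empty layers and trivial moves in the sequence, so that its order depends only on $n$ and $A$. This proves (a) and (b).

For every intermediate state $S$, the difference $S-B$ is a sum of two functions supported in $Q^*$. The first is $\lesssim1$ and has gradient $\lesssim1/\delta$. The second is the partly loaded cargo. For some $0\le i\le\log_2k$, it is $\lesssim A2^{id}$, has gradient $\lesssim A2^{id}/\delta$, and is supported in a set of measure $\lesssim2^{-id}$.

Since $2^{id(1-1/r)}\le k^{d(1-1/r)}=b^{-d/r}k^d\delta^{d/r}$, both functions satisfy the two bounds in (c). The last statement of (c) follows from the way the types were assigned. \qed

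\end{document}
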